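# Return to Equilibrium for Infinitely Extended Matter Coupled to Radiation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Return to equilibrium is known for a confined system in weak contact with black-body radiation. We prove it for a macroscopic body: infinitely many interacting atoms, all coupled to the same massless Bose field. The atoms may fill a slab, a half-space, or all of space except an arbitrarily narrow cone. The coupling strength, the strength of the interatomic forces and the temperature are arbitrary, and disorder and phase transitions are allowed. Under natural non-degeneracy conditions on the coupling, the Liouvillian of every equilibrium state has purely absolutely continuous spectrum, apart from a kernel spanned by the center of the observable algebra. Hence each pure phase attracts all of its normal states.

The proof rests on a structural theorem: modulo the center, the radiation entering and leaving the body generates all observables. We obtain it from the commutator of an incoming and an outgoing pulse focused on the same atom.

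**Keywords:** return to equilibrium, KMS state, Liouvillian, quantum spin system, asymptotic field

## 1 Introduction

A body in equilibrium with thermal radiation is expected to forget every local disturbance. This property, return to equilibrium (RTE), can be read off from the spectrum of the Liouvillian. It has been established for a single confined system with small coupling constant, by spectral deformation [JP1, BFS] and by positive commutators [M, DJ, FM].

We treat bodies made of infinitely many interacting atoms at positive density. The total coupling to the field is then infinite, the spectrum of the uncoupled matter is unknown, and there may be several phases at one temperature. We prove RTE in each pure phase, for all couplings and temperatures.

Our main technical result says that the incoming and outgoing radiation fields generate the observable algebra, up to its center. It takes the place of the Mourre estimate and of the Fermi Golden Rule Condition.

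The method has limits. It needs a cone of directions free of matter, so a crystal filling all of $\mathbb R^3$ is not covered. It uses field modes of arbitrarily high frequency, and it gives no rate of convergence.

### 1.1 A class of infinitely extended systems

**The matter.** The atoms sit at the points of a set $\Gamma\subset\mathbb R^3$, any two of which are at distance at least $d>0$. The atom at $y$ is described by a full matrix algebra $\mathfrak A_y$, and $\mathfrak A$ is the quasi-local $C^*$-algebra generated by these. The atoms interact through selfadjoint operators $\Phi(X)$ supported in the finite sets $X\subset\Gamma$. We require only that $\sum_{X\ni y}\|\Phi(X)\|<\infty$ for each $y$. For local $A$ we set
$$\delta(A)=i\sum_X[\Phi(X),A].$$

**The field and the coupling.** The one-particle space is $L^2(\mathbb R^3;\mathbb C^m)$, with inner product antilinear in the first argument. We write $\phi(f)=2^{-1/2}(a^*(f)+a(f))$ and $f_t=e^{-it|k|}f$, and $H_f$ is the second quantization of $|k|$. The formal Hamiltonian is
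$$H=\sum_X\Phi(X)+H_f+\sum_jG_j\otimes\phi(g_j),\qquad g_j(k)=e^{-ik\cdot y}\varrho(k)\,e_\mu(\hat k).\tag{1.1}$$
Here $j=(y,\mu)\in\Gamma\times\{1,\dots,r\}$ and $\hat k=k/|k|$. The $G_j\in\mathfrak A_y$ are selfadjoint, with $\sup_j\|G_j\|<\infty$; they include the coupling constant. We make three assumptions.

**(A1)** There is a nonempty open cone $\mathcal C\subset\mathbb R^3\setminus\{0\}$ containing only finitely many atoms.

**(A2)** The scalar function $\varrho$ is smooth on $\mathbb R^3\setminus\{0\}$ and does not vanish for large $|k|$. The functions $e_1,\dots,e_r\in C^\infty(S^2;\mathbb C^m)$ are linearly independent on every nonempty open subset of $S^2$.

**(A3)** If a unital $C^*$-subalgebra $\mathfrak B\subset\mathfrak A$ contains all $G_j$, and contains $\delta(Z)$ for every local $Z\in\mathfrak B$ commuting with all $G_j$, then $\mathfrak B=\mathfrak A$.

*Example 1: spins in the electromagnetic field.* Take $r=m=3$ and $G_{y\mu}=\lambda S^\mu_y$ with $\lambda\ne0$. Take $\varrho=i|k|^{1/2}e^{-k^2}$ and $e_\mu=\hat k\times n_\mu$, where $n_\mu$ is the standard basis of $\mathbb R^3$. This is the Zeeman coupling. The spin matrices generate $\mathfrak A$, so (A3) holds for *every* $\Phi$. The same is true for three scalar fields, $e_\mu=n_\mu$.

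*Example 2: two-level atoms in a scalar field.* Take $r=m=1$, $e_1=1$, $\varrho$ as above, and $G_y=\lambda\sigma^1_y$ with $\lambda\neq0$. Let $\Phi$ consist of terms $\epsilon_y\sigma^3_y$ with $\epsilon_y\neq0$, and of arbitrary summable exchange terms $J^a_{yy'}\sigma^a_y\sigma^a_{y'}$, $a=1,2,3$. Averaging $\delta(\sigma^1_y)$ over conjugations by the $\sigma^1_{y'}$, $y'\neq y$, leaves $-2\epsilon_y\sigma^2_y$. So (A3) holds.

**Equilibrium states.** We use the test functions
$$\mathcal D_\pm=C_c^\infty(\pm\mathcal C;\mathbb C^m),\qquad\mathcal D=\mathcal D_++\mathcal D_-.$$
If the body lies in a half-space, we can take for $\mathcal C$ the complementary half-space, and $\mathcal D$ is then dense in $L^2$. For a narrower cone, the modes outside $\mathcal C\cup-\mathcal C$ still act on the atoms, but we do not list them among the generators of the observable algebra.

Let $\mathfrak M$ be a von Neumann algebra on a Hilbert space $\mathcal H$, with a cyclic and separating unit vector $\Omega$. Let $\alpha_t=e^{itL}\cdot e^{-itL}$ be a dynamics on $\mathfrak M$ such that $L\Omega=0$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$ is a $\beta$-KMS state, $0<\beta<\infty$. Suppose that $\mathfrak M$ contains $\mathfrak A$ as a unital subalgebra. We write $A(t)=\alpha_t(A)$ and
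$$V^f(t)=\sum_j\mathrm{Im}\langle f_t,g_j\rangle\,G_j(t),\qquad f\in\mathcal D.$$
The sum converges in norm (Appendix A.1). We call $\omega$ an *equilibrium state* of (1.1), and $L$ its *Liouvillian*, if the following hold.

**(E1)** $\mathfrak M$ contains unitaries $W(f)$, $f\in\mathcal D$, commuting with $\mathfrak A$, such that $W(f)W(f')=e^{-\frac i2\mathrm{Im}\langle f,f'\rangle}W(f+f')$ and $W(sf)=e^{is\phi(f)}$ with $\phi(f)$ selfadjoint.

**(E2)** $\alpha_t(\phi(f_t))=\phi(f)+\int_0^tV^f(s)\,ds$ for all $f\in\mathcal D$.

**(E3)** $Z(t)=Z+\int_0^t\alpha_s(\delta Z)\,ds$ for every local $Z\in\mathfrak A$ commuting with all $G_j$.

**(E4)** The time translates of $\mathfrak A$ and of the $W(f)$ generate $\mathfrak M$.

Conditions (E2) and (E3) are part of the Heisenberg equations of (1.1). Theorem 2.4 constructs such states as thermodynamic limits. We denote the center of $\mathfrak M$ by $\mathfrak Z$, and call $\omega$ a *pure phase* if $\mathfrak Z=\mathbb C$.

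### 1.2 Spectral characterization of RTE

The KMS condition implies that central elements are conserved [BR, Section 5.3], so $\overline{\mathfrak Z\Omega}\subset\ker L$. Let $E:\mathfrak M\to\mathfrak Z$ be the conditional expectation defined by $\omega(zE(A))=\omega(zA)$ for $z\in\mathfrak Z$. If $\omega'$ is a normal state, then $\omega'\circ E$ is the normal $\beta$-KMS state which agrees with $\omega'$ on $\mathfrak Z$.

**Proposition 1.1.** *Suppose that $L$ is purely absolutely continuous on $(\mathfrak Z\Omega)^\perp$. Then $\omega'(\alpha_t(A))\to\omega'(E(A))$ as $t\to\pm\infty$, for every normal state $\omega'$ and every $A\in\mathfrak M$.*

*Proof.* By the Riemann–Lebesgue lemma, $\alpha_t(A)\Omega\to E(A)\Omega$ weakly. Since $\mathfrak M'\Omega$ is dense and $\alpha_t(A)$ is bounded, $\alpha_t(A)\to E(A)$ $\sigma$-weakly. ∎

### 1.3 The method

The positive commutator estimate of [M] compares the coupling with the number operator of the field. For an infinite body no such relative bound holds, so we argue differently.

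A wave arriving through the cone $\mathcal C$ commutes asymptotically with observables of the remote past. A wave leaving through it commutes asymptotically with those of the remote future. It follows that a conserved quantity commutes with both kinds of waves. The same is true, in a suitable sense, of any vector in the singular subspace of $L$.

This linear information is not enough, because an infinite body has many modes of motion that do not radiate into the cone. We therefore pass to the algebra generated by the asymptotic fields. The commutator of an incoming and an outgoing field is a retarded response function of the matter. If both fields are short pulses focused on the same atom, then only that atom contributes, and in the limit we obtain operators acting on it. Every atom can be reached in this way, however deep it lies in the body.

## 2 Main results

We assume (A1)–(A3) and fix an equilibrium state. For $f\in\mathcal D_\pm$, the norm of $V^f(t)$ decays rapidly as $t\to\pm\infty$ (Appendix A.1). We can thus define the outgoing ($+$) and incoming ($-$) fields
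$$\phi_\pm(f)=\phi(f)+\int_0^{\pm\infty}V^f(s)\,ds,\qquad f\in\mathcal D_\pm.\tag{2.1}$$
They are selfadjoint on the domain of $\phi(f)$. Let $\mathfrak R\subset\mathfrak M$ be the von Neumann algebra generated by all $e^{i\phi_\pm(f)}$.

**Theorem 2.1 (The radiation generates the observables).** *The algebra $\mathfrak M$ is generated by $\mathfrak R$ and $\mathfrak Z$.*

**Theorem 2.2 (Spectrum of $L$).** *We have $\ker L=\overline{\mathfrak Z\Omega}$, and $L$ is purely absolutely continuous on the orthogonal complement of its kernel.*

Together with Proposition 1.1, this gives RTE.

**Corollary 2.3 (Return to equilibrium).** *Every normal state $\omega'$ converges under the dynamics to the $\beta$-KMS state $\omega'\circ E$. In a pure phase,*
$$\lim_{t\to\pm\infty}\omega'(\alpha_t(A))=\omega(A)\qquad\text{for all }A\in\mathfrak M.$$

*Remarks.* 1. Every conserved observable is central. In Example 1, therefore, no amount of disorder in $\Phi$ produces a local integral of motion anywhere in the body.

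2. For finite $\Gamma$, take $\mathcal C=\mathbb R^3\setminus\{0\}$. The usual KMS state of the coupled system is then a pure phase. So Corollary 2.3 contains RTE for $N$-level systems satisfying (A2) and (A3), with no smallness condition.

Our last theorem supplies equilibrium states. It uses infrared and ultraviolet conditions with the exponents of [M], and a bound on the static forces transmitted by the field:
$$|\varrho(k)|\le C|k|^p\ \ (|k|\le1),\qquad|\varrho(k)|\le C|k|^{-q}\ \ (|k|\ge1),\qquad p>0,\ \ q>5/2,\tag{2.2}$$
$$\sum_{j'}\big|\mathrm{Re}\langle g_j,|k|^{-1}g_{j'}\rangle\big|<\infty\quad\text{for each }j.\tag{2.3}$$

Let $\Lambda_n\uparrow\Gamma$ be finite sets. Let $H_n$ be selfadjoint operators supported in $\Lambda_n$ with $i[H_n,A]\to\delta(A)$ for each local $A$; this allows for boundary conditions. Let $\omega_n$ be the $\beta$-KMS state of the finite body $\Lambda_n$, with Hamiltonian $H_n$, coupled to the field as in (1.1).

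**Theorem 2.4 (Thermodynamic limit).** *Assume (2.2) and (2.3). Along any free ultrafilter, the correlation functions $\omega_n(B_1(t_1)\cdots B_l(t_l))$ of local atomic observables and Weyl operators $W(f)$, $f\in\mathcal D$, converge to those of an equilibrium state.*

For the scalar fields of Examples 1 and 2, the terms in (2.3) have Gaussian decay, so the condition holds for every $\Gamma$. For the electromagnetic field they are $O(|y-y'|^{-3})$, so it holds for slabs. For an electromagnetic half-space the dipolar forces just fail to be summable. Theorems 2.1 and 2.2 apply to every equilibrium state in that case too, but we do not prove that the limit exists.

## 3 Review of previous results

The spectral approach to RTE is due to Jakšić and Pillet [JP1]. It was developed by Bach, Fröhlich and Sigal [BFS], Merkli [M], Dereziński and Jakšić [DJ], and Fröhlich and Merkli [FM]. De Roeck and Kupiainen [DK] gave a proof by polymer expansion. All these works concern a confined system at small coupling, under a Fermi Golden Rule Condition. A recent account is [DJP2].

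Less is known at strong coupling. Könenberg, Merkli and Song [KöMS] treat the spin-boson model with arbitrary coupling and small tunneling term. Møller [Mø] develops Mourre theory for fully coupled finite systems, and lists ergodicity and mixing among the problems of the subject. In classical mechanics there is a non-perturbative result for a finite system [JP2].

For infinitely extended matter, RTE is known for quasi-free and related solvable dynamics, and for weak local perturbations of them; see [R, HR] and [BR, Section 5.4]. For general interacting spin systems there are structural results on the approach to equilibrium [JPS]. We know of no earlier proof of RTE for infinitely many generally interacting atoms that share one radiation field.

Several of our tools are borrowed.

- Asymptotic fields are constructed by Cook's method, as in [HK].
- The simultaneous use of both time directions is an operator version of the Hopf argument, in the form that yields mixing [Ba, CHT].
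- Recovering a medium from the nonlinear interaction of waves meeting at a point is an idea from inverse problems [KLU, SUW].
- In Theorem 2.4 we follow the Green's function approach to infinite systems [BR, Section 6.3]. We use ultraproducts [AH] and a Duhamel function inequality of the type found in [DLS].

The new step is Section 5, where focused pulses identify the algebra generated by the asymptotic fields.

## 4 Proof of Theorem 2.1: step 1

In this section we compute commutators of the asymptotic fields, and show that conserved quantities commute with $\mathfrak R$.

### 4.1 Commutators of asymptotic fields

Let $X$ be selfadjoint, and let $Y$ be selfadjoint or bounded. We write $[X,Y]=C$ if $C$ is bounded, $D(X)\cap D(Y)$ is dense, and on this domain
$$\langle X\xi,Y\eta\rangle-\langle Y^*\xi,X\eta\rangle=\langle\xi,C\eta\rangle .$$
We use three standard facts.

(a) If $X$ and $Y$ are affiliated with $\mathfrak R$, then $C\in\mathfrak R$. Indeed, the unitaries of $\mathfrak R'$ preserve both the domain and the form.

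(b) If $Y$ is bounded, then $Y$ preserves $D(X)$ and $\|[e^{iX},Y]\|\le\|C\|$.

(c) The Weyl relations give $[\phi(f),\phi(f')]=i\,\mathrm{Im}\langle f,f'\rangle$ and $\|[\phi(f),W(f')]\|=|\mathrm{Im}\langle f,f'\rangle|$.

By (E2), for every $t$,
$$\phi_\pm(f)=\alpha_t(\phi(f_t))+\int_t^{\pm\infty}V^f(s)\,ds.\tag{4.1}$$
Since $\alpha_t(V^{f_t}(s))=V^f(s+t)$, this says that $\phi_\pm(f)=\alpha_t(\phi_\pm(f_t))$. In particular, $\mathfrak R$ is invariant under the dynamics.

**Proposition 4.1.** *For $A\in\mathfrak A$ and $f\in\mathcal D_\pm$,*
$$[\phi_\pm(f),A(t)]=\int_t^{\pm\infty}[V^f(s),A(t)]\,ds.\tag{4.2}$$
*For $f\in\mathcal D_-$ and $f'\in\mathcal D_+$,*
$$[\phi_-(f),\phi_+(f')]=i\,\mathrm{Im}\langle f,f'\rangle-\iint_{s<t}[V^f(s),V^{f'}(t)]\,ds\,dt.\tag{4.3}$$

*Proof.* The integrals converge absolutely by (A.1). Formula (4.2) follows from (4.1), because $\alpha_t(\phi(f_t))$ commutes with $\alpha_t(\mathfrak A)$.

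As a form on $D(\phi(f))\cap D(\phi(f'))$, the left side of (4.3) equals
$$[\phi(f),\phi(f')]-\int_{-\infty}^0[V^f(s),\phi(f')]\,ds+\int_0^\infty[\phi_-(f),V^{f'}(t)]\,dt.$$
We have $V^f(s)\in\alpha_s(\mathfrak A)$ and $\phi(f')=\alpha_s(\phi(f'_s))+\int_s^0V^{f'}(t)\,dt$. So the second term is the part $s<t<0$ of the double integral in (4.3), with its sign. By (4.2), the third term is the part with $t>0$. ∎

### 4.2 Asymptotic commutativity

Let $\mathfrak M_0$ be the $*$-algebra generated by the time translates of $\mathfrak A$ and of the $W(f)$. By (E4), $\mathfrak M_0\Omega$ is dense. Let $\mathcal B_\pm$ be the set of operators
$$B=\int\gamma(\tau)\,\alpha_\tau\big(e^{i\phi_\pm(f)}\big)\,d\tau,$$
where $f\in\mathcal D_\pm$ and $\gamma$ is a centered Gaussian density. The set $\mathcal B_+\cup\mathcal B_-$ is closed under adjoints and generates $\mathfrak R$.

Each such $B$ is entire analytic for $\alpha$. If $J$ is the modular conjugation, then $\hat B=J\alpha_{i\beta/2}(B^*)J$ belongs to $\mathfrak M'$ and satisfies $\hat B\Omega=B\Omega$. Consequently
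$$(B-\hat B)A\Omega=[B,A]\Omega\qquad\text{for all }A\in\mathfrak M.\tag{4.4}$$

**Proposition 4.2.** *For $B\in\mathcal B_\pm$ and $A\in\mathfrak M_0$, the norm $\|(B-\hat B)e^{itL}A\Omega\|$ decays faster than any inverse power as $t\to\pm\infty$. Moreover, every $\alpha$-invariant element of $\mathfrak M$ commutes with $\mathfrak R$.*

*Proof.* We claim that $\|[\phi_\pm(f),A(t)]\|$ decays rapidly as $t\to\pm\infty$. For $A\in\mathfrak A$ this follows from (4.2) and (A.1). For $A=W(f')$, formula (4.1) gives an additional term of norm $|\mathrm{Im}\langle f_t,f'\rangle|$, and $\langle f_t,f'\rangle$ is a Schwartz function of $t$. The Leibniz rule extends the claim to $\mathfrak M_0$.

By (b), the bounded function $\|[e^{i\phi_\pm(f)},A(t)]\|$ has the same decay, and so does its convolution with $\gamma$. The first assertion now follows from (4.4).

By density, $(B-\hat B)e^{itL}\to0$ strongly as $t\to\pm\infty$. If $X\in\mathfrak M$ is invariant, then $[B,X]\Omega=(B-\hat B)e^{itL}X\Omega$ for all $t$. Hence $[B,X]\Omega=0$, and $[B,X]=0$ because $\Omega$ is separating. ∎

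## 5 Proof of Theorem 2.1: step 2

Fix an atom $y$, and let $\mathcal V_y$ be the real span of $G_{y1},\dots,G_{yr}$. A *profile* is a real Schwartz function on $\mathbb R$ whose Fourier transform has compact support in $\{1<|\kappa|<2\}$. Derivatives of profiles are profiles.

### 5.1 Focusing on one atom

**Lemma 5.1.** *Let $G\in\mathcal V_y$, let $a$ be a profile, and fix a sign. For large $n$ there are $f_n\in\mathcal D_\pm$ such that*
$$V^{f_n}(t)=n\,a(nt)\,G(t)+E_n(t),$$
*where, for every $M$,*
$$\begin{aligned}\|E_n(t)\|&\le Cn(1+|t|)^4&&\text{for all }t,\\ \|E_n(t)\|&\le C_Mn^{-M}(1+|t|)^{-M}&&\text{for }\pm t\ge-d/2.\end{aligned}\tag{5.1}$$

*Proof.* We first find a free line of sight. Take a closed circular cone contained in $\mathcal C\cup\{0\}$. Its translate by $y$ lies in $\mathcal C$ outside a bounded set, so it contains finitely many atoms. Remove the corresponding rays from its interior. This leaves a nonempty open cone $\mathcal K\subset\mathcal C$ such that $y+\mathcal K$ contains no atom.

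Write $G=\sum_\mu c_\mu G_{y\mu}$ with real $c_\mu$. By (A2), there is a smooth $v:S^2\to\mathbb C^m$, supported in $\pm\mathcal K$, with $\int_{S^2}\overline{e_\mu}\cdot v=c_\mu$ for all $\mu$. Choose $b\in C_c^\infty(1,2)$ with $a(t)=-\mathrm{Im}\int b(\kappa)e^{-i\kappa t}d\kappa$. Set
$$h(k)=|k|^{-2}b(|k|)\,v(\hat k),\qquad f_n(k)=n^{-2}\,e^{-ik\cdot y}\;\overline{\varrho(k)}^{\,-1}\,h(k/n).$$
By (A2), $f_n\in\mathcal D_\pm$ for large $n$. A change of variables gives
$$\langle g_{y'\mu},(f_n)_t\rangle=n\,u_\mu\big(nt,n(y'-y)\big),\qquad u_\mu(t,x)=\int\overline{e_\mu(\hat k)}\cdot h(k)\,e^{i(k\cdot x-|k|t)}\,dk.$$
Since $-\mathrm{Im}\,u_\mu(t,0)=c_\mu a(t)$, the atom $y$ contributes exactly $n\,a(nt)G(t)$ to $V^{f_n}(t)$.

For any other atom, $x=y'-y$ satisfies $|x|\ge d$ and $x\notin\mathcal K$. Lemma A.1(i) bounds its contribution by $Cn(1+|t|)^4|x|^{-4}$. If $\pm t\ge-d/2$, then either $\pm t\ge0$ or $|t|\le|x|/2$. In both cases Lemma A.1(ii) gives the bound $C_Mn(n|t|+n|x|)^{-M}$. Summing over $y'$ proves (5.1). ∎

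**Proposition 5.2.** *Let $G,G'\in\mathcal V_y$, let $a,a'$ be profiles, and let $A\in\mathfrak R\cap\mathfrak A$. The operators*
$$P_n=\int_{-\infty}^0a(s)\,[G(s/n),A]\,ds,\qquad Q_n=\iint_{s<t}a(s)a'(t)\,[G(s/n),G'(t/n)]\,ds\,dt$$
*lie within norm distance $O(n^{-M})$ of $\mathfrak R$, for every $M$.*

*Proof.* Take $f_n\in\mathcal D_-$ for the pair $(G,a)$ and $f_n'\in\mathcal D_+$ for $(G',a')$, with error terms $E_n$ and $E'_n$. By (4.2) and (a), $\int_{-\infty}^0[V^{f_n}(s),A]\,ds$ lies in $\mathfrak R$. By (5.1), it differs from $P_n$ by $O(n^{-M})$.

By (4.3) and (a), $\iint_{s<t}[V^{f_n}(s),V^{f'_n}(t)]\,ds\,dt$ lies in $\mathfrak R$. It differs from $Q_n$ by
$$\iint_{s<t}[E_n(s),V^{f_n'}(t)]\,ds\,dt+\iint_{s<t}n\,a(ns)\,[G(s),E'_n(t)]\,ds\,dt.$$
In the first term we integrate over $s$ first, and use the following consequences of (5.1), valid for every $M$.

- For $t\le d/2$: $\ \int_{-\infty}^t\|E_n\|\le C_Mn^{-M}(1+|t|)^{-M}$ and $\|V^{f_n'}(t)\|\le Cn(1+|t|)^4$.
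- For $t>d/2$: $\ \int_{-\infty}^t\|E_n\|\le Cn(1+t)^5$ and $\|V^{f_n'}(t)\|\le C_Mn^{-M}(1+t)^{-M}$.

So the first term is $O(n^{-M})$ for every $M$. The second is treated in the same way, integrating over $t$ first and splitting at $s=-d/2$. ∎

### 5.2 Recovering the coupling operators

**Proposition 5.3.** *For $G,G'\in\mathcal V_y$ and $t\in\mathbb R$, the operators $[G,G']$ and $G(t)-G$ belong to $\mathfrak R$.*

*Proof.* Fix a profile $w$ with $w(0)\ne0$. Dots denote derivatives. We repeatedly use that a strong limit of operators whose distance to $\mathfrak R$ tends to zero lies in $\mathfrak R$.

*Leading order.* Take $a=\dot w$ and $a'=w$ in Proposition 5.2. By dominated convergence,
$$P_n\to w(0)\,[G,A],\qquad Q_n\to\|w\|_2^2\,[G,G']$$
strongly. Hence $[G,G']\in\mathfrak R$, and $\mathfrak R\cap\mathfrak A$ is invariant under $\mathrm{ad}\,G=[G,\cdot\,]$.

Let $\mathfrak g$ be the real Lie algebra generated by $i\mathcal V_y$. Its derived algebra $[\mathfrak g,\mathfrak g]$ is spanned by iterated commutators, so it lies in $\mathfrak R$. As a Lie algebra of anti-Hermitian matrices, $\mathfrak g$ is the sum of its center and $[\mathfrak g,\mathfrak g]$. We can therefore write
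$$G=Z+S,$$
where $Z,S\in\mathfrak A_y$ are selfadjoint, $S\in\mathfrak R$, and $Z$ commutes with $S$ and with all $G_j$. Since $\mathfrak R$ is invariant, $S(t)\in\mathfrak R$ for all $t$. By (E3), it remains to show that $\delta Z\in\mathfrak R$.

*Next order.* By (E3), the operator $n(Z(t/n)-Z(s/n))$ has norm at most $\|\delta Z\|\,|t-s|$ and tends strongly to $(t-s)\,\delta Z$. We now take $a=\ddot w$, $a'=w$, $A=S$ and $G'=G$ in Proposition 5.2, and use
$$\int_{-\infty}^0s\,\ddot w(s)\,ds=-w(0),\qquad\iint_{s<t}(t-s)\,\ddot w(s)w(t)\,ds\,dt=\|w\|_2^2 .$$
First,
$$[G(s),S]=[S(s),S]+[Z(s)-Z,S].$$
The first term on the right lies in $\mathfrak R$. We discard its contribution to $P_n$, multiply by $n$ and let $n\to\infty$. This gives $[\delta Z,S]\in\mathfrak R$. Second,
$$[G(s),G(t)]=[S(s),S(t)]+[Z(s)+S(s),\,Z(t)-Z(s)]-[Z(t)-Z(s),\,S(t)].$$
The same procedure, applied to $Q_n$, gives $[Z+2S,\delta Z]\in\mathfrak R$. Thus $[Z,\delta Z]\in\mathfrak R\cap\mathfrak A$.

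Since $Z$ is a Hermitian matrix, $\mathrm{ad}\,Z$ is diagonalizable on $\mathfrak A$, with finitely many eigenvalues. So there is a polynomial $\pi$ with $\mathrm{ad}\,Z=\pi(\mathrm{ad}\,Z)(\mathrm{ad}\,Z)^2$. Applying this identity to $-i\sum_{X\ni y}\Phi(X)$ gives
$$\delta Z=\pi(\mathrm{ad}\,Z)\,[Z,\delta Z].$$
The algebra $\mathfrak R\cap\mathfrak A$ is invariant under $\mathrm{ad}\,Z=\mathrm{ad}\,G-\mathrm{ad}\,S$. Hence $\delta Z\in\mathfrak R$. ∎

### 5.3 End of the proof of Theorem 2.1

By the mean ergodic theorem, and because $\Omega$ is separating, the strong limits
$$\bar G_j=\lim_{T\to\infty}\frac1T\int_0^TG_j(t)\,dt$$
exist in $\mathfrak M$. They are $\alpha$-invariant, so they commute with $\mathfrak R$ by Proposition 4.2. By Proposition 5.3, $G_j-\bar G_j\in\mathfrak R$.

We claim that the $\bar G_j$ commute with each other. Put $c=[\bar G_j,\bar G_{j'}]$. Then
$$c=[G_j,G_{j'}]-[G_j-\bar G_j,\;G_{j'}-\bar G_{j'}].$$
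The first commutator on the right vanishes for different atoms, and lies in $\mathfrak R$ for the same atom. So $c\in\mathfrak R$, and $c^*$ commutes with $\bar G_j$. By the KMS condition, $\omega(\bar G_jA)=\omega(A\bar G_j)$ for all $A\in\mathfrak M$. Hence
$$\omega(c^*c)=\omega(c^*\bar G_j\bar G_{j'})-\omega(\bar G_jc^*\bar G_{j'})=0,$$
and $c=0$.

Let $\mathfrak N$ be the von Neumann algebra generated by $\mathfrak R$ and the $\bar G_j$. It is invariant under the dynamics and contains all $G_j$. By (2.1), it contains all $W(f)$. By (E3), it contains $\delta Z$ whenever it contains a local $Z$ commuting with all $G_j$. So (A3), applied to $\mathfrak N\cap\mathfrak A$, gives $\mathfrak A\subset\mathfrak N$, and (E4) gives $\mathfrak N=\mathfrak M$.

Each $\bar G_j$ commutes with the generators of $\mathfrak N$, so it lies in $\mathfrak Z$. This proves Theorem 2.1. ∎

## 6 Proof of Theorem 2.2

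Let $\mathcal H_s$ be the sum of the pure point and singular continuous subspaces of $L$, and let $P_s$ be the projection onto it. Since $\overline{\mathfrak Z\Omega}\subset\ker L\subset\mathcal H_s$, it suffices to show that $\mathcal H_s\subset\overline{\mathfrak Z\Omega}$.

### 6.1 Singular vectors commute with the radiation

The F. and M. Riesz theorem states that a finite complex measure on $\mathbb R$ whose Fourier transform vanishes on a half-line is absolutely continuous [Ko]. We need the following variant.

**Lemma 6.1.** *If $\hat\mu(t)=\int e^{itu}d\mu(u)$ is square integrable on a half-line, then the finite complex measure $\mu$ is absolutely continuous.*

*Proof.* We may assume that $\hat\mu\in L^2(0,\infty)$. Choose $v\in L^2(\mathbb R)$ with $\hat v=\hat\mu\,1_{t>0}$, and set $\nu=\mu-v\,du$. The measure $(1-iu)^{-1}\nu$ is finite. Its Fourier transform is $\int_0^\infty e^{-\tau}\hat\nu(t+\tau)\,d\tau$, which vanishes for $t>0$. So $\nu$ is absolutely continuous, and hence so is $\mu$. ∎

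Let $B\in\mathcal B_\pm$, $A\in\mathfrak M_0$ and $\zeta\in\mathcal H$. The function $\langle\zeta,(B-\hat B)e^{itL}A\Omega\rangle$ is the Fourier transform of a complex spectral measure of $L$. By Proposition 4.2 and Lemma 6.1, this measure has no singular part. Thus $\langle\zeta,(B-\hat B)P_sA\Omega\rangle=0$. By density,
$$B\xi=\hat B\xi\qquad\text{for all }\xi\in\mathcal H_s,\quad B\in\mathcal B_+\cup\mathcal B_-.\tag{6.1}$$

### 6.2 Singular vectors are central

The modular operator is $e^{-\beta L}$. The vectors $\xi\in\mathcal H_s\cap D(e^{-\beta L/2})$ are dense in $\mathcal H_s$. For such a $\xi$, define
$$T_0A'\Omega=A'\xi,\qquad A'\in\mathfrak M'.$$
The operator $A'\Omega\mapsto A'Je^{-\beta L/2}\xi$ is a densely defined formal adjoint of $T_0$, so $T_0$ is closable; see [BR, Proposition 2.5.9]. Its closure $T$ commutes with $\mathfrak M'$.

Let $B\in\mathcal B_+\cup\mathcal B_-$. Then $BA'\Omega=A'\hat B\Omega$ lies in the domain of $T_0$, and by (6.1),
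$$T_0BA'\Omega=A'\hat B\xi=A'B\xi=BT_0A'\Omega.$$
Hence $BT\subset TB$, and the same holds for $B^*$. The bounded operators with these two properties form a von Neumann algebra. It contains $\mathfrak R$ and $\mathfrak M'\supset\mathfrak Z$, so by Theorem 2.1 it also contains $\mathfrak M$.

Therefore $T$ is affiliated with $\mathfrak M\cap\mathfrak M'=\mathfrak Z$, and $\xi=T\Omega\in\overline{\mathfrak Z\Omega}$. This proves Theorem 2.2. ∎

## A Appendix

### A.1 Free waves

**Lemma A.1.** *Let $\mathcal K$ be an open cone, let $h\in C_c^\infty(\pm\mathcal K\setminus\{0\})$, and set $u(t,x)=\int h(k)e^{i(k\cdot x-|k|t)}dk$.*

*(i) For all $t$ and $x$, we have $|u(t,x)|\le C(1+|t|)^4(1+|x|)^{-4}$.*

*(ii) For every $M$, we have $|u(t,x)|\le C_M(1+|t|+|x|)^{-M}$ in each of the regions*
$$\{|t|\le|x|/2\},\qquad\{|t|\ge2|x|\},\qquad\{\pm t\ge0,\ x\notin\mathcal K\}.$$

*Proof.* For (i), integrate by parts four times in $k$. For (ii), the gradient $x-t\hat k$ of the phase has modulus at least $c(|t|+|x|)$ on the support of $h$. This is clear in the first two regions. In the third it follows by homogeneity and compactness, since the gradient does not vanish there for $(t,x)\ne0$. Repeated integration by parts gives the bound. ∎

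For $f\in\mathcal D_\pm$, the function $\langle g_{y\mu},f_t\rangle$ has the form $u(t,y)$ with $\mathcal K=\mathcal C$. The sum $\sum_y(1+|y|)^{-4}$ is finite. We use the third region for the atoms outside $\mathcal C$, and the second for the finitely many atoms inside it. This gives
$$\|V^f(t)\|\le C(1+|t|)^4\ \ \text{for all }t,\qquad\|V^f(t)\|\le C_M(1+|t|)^{-M}\ \ \text{for }\pm t\ge0.\tag{A.1}$$

### A.2 Proof of Theorem 2.4

We recall the standard facts about a finite body [BFS, DJP1, DJ, FM]. In the Araki–Woods representation, $\phi(f)$ is defined for $f$ in $\mathfrak h_0=\{f:(1+|k|^{-1/2})f\in L^2\}$. Under (2.2), the coupled system is a $W^*$-dynamical system with a cyclic and separating $\beta$-KMS vector $\Omega_n$ and Liouvillian $L_n$.

The vector $\Omega_n$ is given by a Dyson series whose $l$-th term has at most $l$ quanta and norm at most $C_n^l/\sqrt{l!}$. It therefore lies in the domain of the number operator. Equation (E2) holds for all $f\in\mathfrak h_0$, with the sum restricted to $\Lambda_n$. For an atomic observable $A$,
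$$iL_nA\Omega_n=\Big(i[H_n,A]+\sum_ji[G_j,A]\,\phi(g_j)\Big)\Omega_n.\tag{A.2}$$

The point is to bound the field uniformly in $n$.

**Lemma A.2.** *If $|k|^{-1}f$ and $|k|f$ belong to $\mathfrak h_0$, then $\|\phi(f)\Omega_n\|\le K(f)$, where*
$$K(f)=\beta^{-1/2}\big\||k|^{-1/2}f\big\|+\beta^{1/2}\big\||k|^{1/2}f\big\|+\sum_j\|G_j\|\,\big|\mathrm{Re}\langle f,|k|^{-1}g_j\rangle\big|.$$

*Proof.* Let $X$ be selfadjoint and affiliated with the observable algebra, with $\Omega_n\in D(X)$. By the KMS condition, the spectral measure $\nu_X$ of $L_n$ in the vector $X\Omega_n$ satisfies $d\nu_X(-u)=e^{-\beta u}d\nu_X(u)$. Define the Duhamel seminorm by
$$\|X\Omega_n\|_D^2=\int\frac{1-e^{-\beta u}}{\beta u}\,d\nu_X(u).$$
Since $1\le\frac x2\coth\frac x2\le1+\frac{x^2}{12}$, the symmetry of $\nu_X$ gives
$$\|X\Omega_n\|_D^2\ \le\ \|X\Omega_n\|^2\ \le\ \|X\Omega_n\|_D^2+\frac\beta{12}\int u(1-e^{-\beta u})\,d\nu_X(u).\tag{A.3}$$

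Let $X=\phi(h)$ with $h,|k|h\in\mathfrak h_0$. Differentiating (E2) gives $iL_nX\Omega_n=\dot X\Omega_n$, where
$$\dot X=\phi(i|k|h)+\sum_j\mathrm{Im}\langle h,g_j\rangle\,G_j,$$
with the sum over the atoms in $\Lambda_n$. The canonical commutation relations give $[\dot X,X]=-i\langle h,|k|h\rangle$. Taking the expectation in $\Omega_n$, we find
$$\int u(1-e^{-\beta u})\,d\nu_X=2\int u\,d\nu_X=\langle h,|k|h\rangle.\tag{A.4}$$
In particular, $\|\dot X\Omega_n\|_D^2=\beta^{-1}\langle h,|k|h\rangle$.

For $h=-i|k|^{-1}f$ we have $\dot X=\phi(f)+\sum_j\mathrm{Re}\langle f,|k|^{-1}g_j\rangle G_j$. So $\|\phi(f)\Omega_n\|_D$ is at most the sum of the first and third terms of $K(f)$. Now apply (A.3) to $X=\phi(f)$, and use (A.4) with $h=f$. ∎

By (2.2) and (2.3), the lemma applies to each $g_j$, and $K(g_j)<\infty$. For $f\in\mathcal D$, Lemma A.1(i) shows that $K(f)<\infty$. Since $f_t\to f$ in $C_c^\infty$, we also have $K(f_t-f)\to0$ as $t\to0$.

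**Equicontinuity.** Call a bounded sequence of observables $B_n$ *equicontinuous* if, as $t\to0$,
$$\sup_n\Big(\|(B_n(t)-B_n)\Omega_n\|+\|(B_n(t)-B_n)^*\Omega_n\|\Big)\to0.$$
A fixed local $A\in\mathfrak A$, considered for large $n$, is equicontinuous by (A.2) and Lemma A.2. So is $W(f)$ for $f\in\mathcal D$. Indeed, for $|t|\le1$, (E2) shows that $\alpha_t(W(f))$ is within $C|t|$ of $W(f_{-t})$ in norm, uniformly in $n$. Moreover,
$$\|(W(f_{-t})-W(f))\Omega_n\|\le\tfrac12|\langle f,f_{-t}-f\rangle|+K(f_{-t}-f).$$

**The limit.** We use the following facts about the Ocneanu ultraproduct along a free ultrafilter $\mathcal U$ [AH, Sections 3 and 4]. It is a von Neumann algebra with a faithful normal state $\omega$. It is the image of a $C^*$-algebra of bounded sequences under a $*$-homomorphism $(B_n)\mapsto[B_n]$, and $\omega([B_n])=\lim_{\mathcal U}\omega_n(B_n)$. The modular group of $\omega$ acts termwise. The admissible sequences are those that can be approximated, in the seminorms used above, by sequences with uniformly bounded modular spectrum.

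Convolution with a Fejér kernel shows that equicontinuous sequences are admissible. Thus $\alpha_t([B_n])=[B_n(t)]$ defines a dynamics for which $\omega$ is $\beta$-KMS. Integrals of equicontinuous families commute with $[\,\cdot\,]$, since they are uniform limits of Riemann sums in these seminorms.

Let $\mathfrak M$ be the subalgebra generated by the time translates of the classes of local observables and Weyl operators. Represent it in the GNS space of $\omega$. Then (E4) holds, and the correlation functions converge as claimed.

The algebraic relations in (E1) pass to the limit. The group $s\mapsto W(sf)$ is strongly continuous, because $\|(W(sf)-1)\Omega_n\|\le|s|K(f)$. Equation (E3) passes to the limit because $i[H_n,Z]\to\delta Z$ in norm.

Finally, the resolvent $R(f)=(\phi(f)-i)^{-1}=i\int_0^\infty e^{-s}W(-sf)\,ds$ is the class of the finite-volume resolvents. Equation (E2) is equivalent to the identity between bounded operators
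$$\alpha_t(R(f_t))=R(f)-\alpha_t(R(f_t))\Big(\int_0^tV^f(s)\,ds\Big)R(f).$$
The sum defining $V^f(s)$ converges in norm, uniformly in $n$ and locally uniformly in $s$. So this identity passes to the limit as well. This proves Theorem 2.4. ∎
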